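\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bW}{\mathbb W}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ee}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bo}{\boldsymbol\omega}
\newcommand{\wh}{\widehat}
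\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ent}{Ent}

\title{The mean-field limit of Bose gases with singular interactions\\ at positive temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the Gibbs measure of the Hartree equation on the torus from the grand canonical Gibbs state of a Bose gas with an unbounded interaction potential. In three dimensions we allow repulsive singularities $|x|^{-s}$ for all $s<5/2$, which includes the Coulomb potential. In two dimensions we allow all $s<2$. The potential need not be of positive type. The relative partition function, the Gibbs state (in trace norm), and the reduced density matrices (in the optimal $L^r$ spaces) approach their classical counterparts at a polynomial rate. For $s<2$ the Wick-ordered reduced density matrices converge uniformly, and we show that in three dimensions this fails for $2\le s<5/2$. The proof represents the gas as a Poisson process of Brownian loops. Its main ingredient is an exponential inequality for double Poisson integrals with a nonnegative kernel, which does not involve the diagonal of the kernel.
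\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}
Consider $n$ bosons on a torus of dimension $d\le 3$, with Hamiltonian
\[
\nu\sum_{i=1}^n(\kappa-\Delta_i/2)+\nu^2\sum_{i<j}v(x_i-x_j).
\]
We study the grand canonical ensemble in the \emph{mean-field limit} $\nu\to0$, in which the temperature and the density become large. After a renormalization of the chemical potential, the gas should be described by a classical field $\phi$, whose law is formally proportional to
\begin{equation}\label{formal}
\exp\Big(-\ang{\phi,(\kappa-\Delta/2)\phi}-\frac12\int\dd x\,\dd y\,|\phi(x)|^2v(x-y)|\phi(y)|^2\Big)\,\mathrm D\phi .
\end{equation}

For $d=2,3$ this was proved by Fr\"ohlich, Knowles, Schlein, and Sohinger \cite{FKSS22} and by Lewin, Nam, and Rougerie \cite{LNR21}. The main theorem of \cite{FKSS22} gives uniform convergence of all Wick-ordered reduced density matrices when $v$ is continuous and of positive type. These hypotheses allow one to add the terms $i=j$ to the interaction and write it as a square, which stays nonnegative after renormalization. For the Coulomb potential the added terms are infinite. For a general repulsive potential the resulting quadratic form has no sign.

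In this paper we remove both hypotheses. We prove the main theorem of \cite{FKSS22}, with a rate of convergence, for repulsive singularities in $L^{q_0}$ with $q_0>\max\{1,d/2\}$. We show that the exponent $3/2$ cannot be lowered when $d=3$. Beyond this threshold a further counterterm diverges, but we still obtain convergence of the partition function, the Gibbs state, and the reduced density matrices for singularities $|x|^{-s}$ with $s<5/2$.

Let us describe what was known. The limit was first established for $d=1$ in \cite{LNR15}. For $d=2,3$, a modified Gibbs state was treated in \cite{FKSS17}. That result was extended to unbounded potentials in \cite{Soh}, still for the modified state and with $q_0>3$ when $d=3$. After \cite{FKSS22,LNR21}, much work has concerned bounded potentials of positive type whose range shrinks with $\nu$; these lead to local field theories \cite{FKSS25,NZZ25,CKRT,NYZ,Liang2}. Three-body interactions are considered in \cite{Liang1}.

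The closest work to ours is that of Nam, R.~Zhu, and X.~Zhu \cite{NZZ26}. They treat the true Gibbs state for the Bessel potential $\wh v(k)=(1+|k|^2)^{-\beta/2}$ with $d=2$ and $3/2<\beta\le2$. They prove convergence of the relative free energy, and of the reduced density matrices in $L^2$. We know of no earlier result for the true Gibbs state with an unbounded potential when $d=3$. For Bessel potentials, which behave like $|x|^{\beta-d}$ when $\beta<d$, the comparison is as follows.
\begin{center}
\begin{tabular}{c|cccc}
 & \cite{FKSS22} & \cite{NZZ26} & Theorem \ref{thm:Lr} & Theorem \ref{thm:wick}\\
 & (uniform) & ($L^2$) & ($L^r$) & (uniform)\\ \hline
$d=2$ & $\beta>2$ & $3/2<\beta\le2$ & $\beta>0$ & $\beta>0$\\
$d=3$ & $\beta>3$ & -- & $\beta>1/2$ & $\beta>1$
\end{tabular}
\end{center}
The classical measure \eqref{formal} with such potentials is studied in \cite{Bou,Bri,OOT,DNY}. We do not use these constructions, since our estimates also produce the limiting measure. Trapping potentials and potentials of shrinking range are not considered here.

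\subsection{One-particle space and interaction potential}
Let $d\in\{1,2,3\}$ and $\Lambda=\mathbb R^d/\mathbb Z^d$; other side lengths reduce to this one by scaling. We write $|x|$ for the distance from $x\in\Lambda$ to $0$, and set $\wh f(k)=\int f(x)\ee^{-2\pi\ii k\cdot x}\dd x$ and $\ang k=(1+|k|^2)^{1/2}$. A function is of \emph{positive type} if $\wh f\ge0$.

Fix $\kappa>0$ and let $h=\kappa-\Delta/2$. For $0<\nu\le1$, let $G(x-y)$ and $G_\nu(x-y)$ be the kernels of $h^{-1}$ and $\nu(\ee^{\nu h}-1)^{-1}$. We set
\[
\varrho=G_\nu(0),\qquad m(f)=\int fG_\nu .
\]

\begin{assumption}\label{ass}
We have $v=v_1+v_2$, where $v_1:\Lambda\to[0,\infty]$ is even and Borel, and $v_2$ is real, even, continuous, and of positive type, with $\wh v_2(0)>0$. Moreover, one of the following holds.
\begin{enumerate}[label=(\Alph*)]
\item $v_1\in L^{q_0}$ for some $q_0>\max\{1,d/2\}$.
\item $d=3$ and $C^{-1}|x|^{-1}-C\le v_1(x)\le C|x|^{-s_0}$ for some $C>0$ and $s_0<5/2$.
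\end{enumerate}
\end{assumption}

The decomposition $v=v_1+v_2$ is the usual criterion for superstability \cite{Rue}. It exists for every even $v\ge0$ that is bounded away from zero near the origin: take for $v_2$ the convolution square of a small bump function. It also exists for the periodic Coulomb potential, $\wh v(k)=|k|^{-2}$ for $k\ne0$, with any $\wh v(0)>0$: take for $v_1$ the kernel of $2\pi^2\int_0^\delta\ee^{t\Delta/2}\dd t$ with small $\delta$. The Coulomb potential falls under (A). So do the Bessel potentials with $\beta>0$ for $d=2$ and $\beta>1$ for $d=3$. Those with $d=3$ and $1/2<\beta\le1$ fall under (B).

\subsection{Classical field theory}
Let $\phi$ be the complex Gaussian field with covariance $h^{-1}$. The Fourier modes of its Wick-ordered density are
\[
\fn_k=\sum_{l\in\mathbb Z^d}\Big(\overline{\wh\phi(l+k)}\,\wh\phi(l)-\mathbf 1_{k=0}\,\wh G(l)\Big).
\]
The series converges in $L^q(\P)$ for all $q<\infty$, with norms bounded uniformly in $k$. For a real even trigonometric polynomial $f$ define
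\begin{equation}\label{defWf}
W_f=\frac12\sum_k\wh f(k)|\fn_k|^2-\fn_0\int fG-\frac12\int fG^2 .
\end{equation}
Let $v^K$ be the truncation of $v$ to frequencies $|k|\le K$. Fix $\alpha\in\mathbb R$ and put
\begin{equation}\label{defW}
W=\lim_{K\to\infty}W_{v^K}+\alpha\fn_0,\qquad \zeta=\E\,\ee^{-W}.
\end{equation}
Proposition \ref{prop:coupling} shows that the limit exists in $L^2(\P)$ and that $\ee^{-W}$ has all moments. The correlation functions are, a priori as distributions,
\[
\gamma_p(\bx,\by)=\frac1\zeta\,\E\Big[\ee^{-W}\prod_{i=1}^p\phi(x_i)\overline{\phi(y_i)}\Big],\qquad
\gamma^0_p(\bx,\by)=\sum_{\pi\in S_p}\prod_{i=1}^pG(x_i-y_{\pi(i)}).
\]
With $\gamma_0=\gamma^0_0=1$, their Wick-ordered versions are
\begin{equation}\label{defwick}
\wh\gamma_p(\bx,\by)=\sum_{\substack{I,J\subset\{1,\dots,p\}\\|I|=|J|}}(-1)^{p-|I|}\,\gamma_{|I|}(\bx_I,\by_J)\,\gamma^0_{p-|I|}(\bx_{I^c},\by_{J^c}).
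\end{equation}

\subsection{Quantum many-body system}
Let $\alpha_\nu=\alpha+O(\nu^{c})$ for some $c>0$. On symmetric functions of $n$ variables, let $H_n$ be the form sum of $H^0_n=\nu\sum_ih_i$ and
\begin{equation}\label{defU}
\cU(\bx)=\nu^2\sum_{i<j}v(x_i-x_j)-\wh v(0)\varrho\Big(\nu n-\frac\varrho2\Big)+\big(\alpha_\nu-m(v)\big)(\nu n-\varrho)-\frac12\int vG_\nu^2 .
\end{equation}
The counterterms amount to a chemical potential and an additive constant. On Fock space set $H=\bigoplus_nH_n$ and
\[
Z=\Tr\ee^{-H},\qquad \Gamma_p=\frac1Z\sum_{n\ge p}\frac{n!}{(n-p)!}\Tr_{p+1,\dots,n}\ee^{-H_n}.
\]
The kernel of $\Gamma_p$ is defined at every point by the Feynman--Kac formula. We define $Z^0$ and $\Gamma^0_p$ in the same way from $H^0=\bigoplus_nH_n^0$, and write $\cZ=Z/Z^0$. The Wick-ordered reduced density matrix $\wh\Gamma_p$ is given by \eqref{defwick} with $\Gamma$ in place of $\gamma$, as in \cite{FKSS22}.

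To compare the states themselves, define $\phi_\nu$ by $\wh\phi_\nu=(\wh G_\nu/\wh G)^{1/2}\wh\phi$, and introduce the random coherent state
\[
\Psi=\ee^{-\norm{\phi_\nu}_{L^2}^2/2\nu}\bigoplus_{n\ge0}\frac{(\phi_\nu/\sqrt\nu)^{\otimes n}}{\sqrt{n!}} .
\]

\subsection{Results}
In the following statements $\nu$ is small enough, and $C,c>0$ are independent of $\nu$. We have not optimized the exponents $c$.

\begin{theorem}[Partition function, Gibbs state, and reduced density matrices]\label{thm:Lr}
Under Assumption \ref{ass},
\begin{equation}\label{mainstate}
|\cZ-\zeta|+\Tr\bigg|\frac{\ee^{-H}}Z-\frac1\zeta\,\E\big[\ee^{-W}|\Psi\rangle\langle\Psi|\big]\bigg|\le C\nu^c .
\end{equation}
Let $1\le r<\infty$, with $r<3$ if $d=3$. Then for every $p\ge1$ we have $0\le\nu^p\Gamma_p\le C\gamma^0_p$ pointwise, and
\[
\norm{\nu^p\Gamma_p-\gamma_p}_{L^r}\le C\nu^c .
\]
\end{theorem}

\begin{theorem}[Wick-ordered reduced density matrices]\label{thm:wick}
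Under Assumption \ref{ass}\,(A), for every $p\ge1$ the function $\wh\gamma_p$ is continuous, and
\[
\sup_{\bx,\by}\big|\nu^p\wh\Gamma_p(\bx,\by)-\wh\gamma_p(\bx,\by)\big|\le C\nu^c .
\]
\end{theorem}

\begin{theorem}[Sharpness]\label{thm:sharp}
Suppose that Assumption \ref{ass}\,(B) holds and that $\liminf_{x\to0}|x|^2v_1(x)>0$. Then $\norm{\nu^2\wh\Gamma_2}_{L^\infty}\ge c\nu^{-1}$.
\end{theorem}

\begin{remark}\label{rem:FKSS}
In case (A) we have $m(v)=\int vG+O(\nu^c)$, by interpolation between \eqref{Gfacts} and \eqref{Gdom} below. Hence $\alpha_\nu=m(v)$ is admissible, and no counterterm beyond those of \cite{FKSS22} is needed in the chemical potential. For continuous $v$, the choice $\alpha_\nu=m(v)+\nu v(0)/2$ gives the Hamiltonian of \cite{FKSS22}, up to a convergent constant. If in addition $v$ is of positive type, the condition $\wh v_2(0)>0$ can be dropped (Remark \ref{rem:degenerate}). Thus all potentials on the torus treated in \cite{FKSS22} are covered.
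\end{remark}

\begin{remark}
The exponent $5/2$ marks a change in the classical theory. For the Bessel potential with $d=3$, Wick's rule bounds the variance of $W_{v^K}$ from below by $\frac12\sum_{|k|\le K}\wh v(k)^2\,\wh{G^2}(k)^2$. This diverges for $\beta\le1/2$, so the limit \eqref{defW} does not exist in $L^2$. For real fields the Hartree measure is known to be singular with respect to the free field exactly when $\beta\le1/2$; see \cite[Theorem 1.12]{OOT} and \cite{Bri}. We make no claim about that range.
\end{remark}

\subsection{The loop gas and strategy of proof}
In Ginibre's representation \cite{Gin}, $\cZ=\E\,\ee^{-\cW}$, where the expectation is over a Poisson process of Brownian loops. The counterterms in \eqref{defU} turn $\cW$ into a sum of compensated Poisson integrals,
\[
\cW=\tfrac12I_2(V_v)+I_1(S_v)+\alpha_\nu I_1(T).
\]
Here $V_v$ is the interaction between two loops and $T$ is the duration of a loop. The function $S_v$ is the self-interaction of a loop, renormalized in the manner of Varadhan \cite{Sym}. The difficulty is to bound $\ee^{-\cW}$ in $L^q$, uniformly in $\nu$.

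We do this using Proposition \ref{prop:poisson}. It states that a double Poisson integral with a small nonnegative kernel has a bounded negative exponential moment, once a penalty involving the \emph{square} of the associated integral operator is added. For the loop gas this square is dominated by the interaction with another potential $u$, which is continuous and of positive type for every admissible $v$. For short loops, $u$ is also pointwise much smaller than $1+v_1$. A small fraction of the original repulsion therefore pays for the penalty.

The proof of Proposition \ref{prop:poisson} uses the entropy-optimal change of intensity of a Poisson process \cite{BDM,KL}, the analogue of F\"ollmer's drift (see \cite{Leh}). The use of such formulas for ultraviolet stability, in the Gaussian setting, is due to Barashkov and Gubinelli \cite{BG}.

To identify the limit we couple the loops to $\phi$. The free state is a Gaussian mixture of coherent states \cite{Gla}, so its particles form a Cox process \cite{Mac}. Representations of this kind were recently applied to classical field limits in \cite{Liang1,Liang2} and to the condensed gas in \cite{DNR}. Pointwise domination of density matrices also appears in \cite{Liang2}. For the correlation functions we borrow two ideas from \cite{FKSS22}: Wick ordering suppresses short open paths, and the interaction can be switched off near the ends of a path.

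\subsection{Outline of the paper}
Section \ref{sec:prelim} collects standard tools. Section \ref{sec:loops} contains the loop representation and the $L^2$ estimates, and Section \ref{sec:stab} the stability bound. Section \ref{sec:mf} compares the quantum and classical theories. The theorems are deduced in Section \ref{sec:proofs}. Assumption \ref{ass} is in force throughout.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic notations}
Constants may depend on $d,\kappa,v$, the family $(\alpha_\nu)$, and fixed exponents such as $p$ and $q$. They never depend on $\nu$. Sums over durations $T$ and time lags $r$ run over $\nu\mathbb N^*=\{\nu,2\nu,\dots\}$. We write $\bar T=T\wedge1$, and often use that $\nu\sum_{T\le R}T^\lambda\le CR^{1+\lambda}$ for $\lambda>-1$.

By Sobolev embedding we can fix $q_0\in(1,2]$, $b\in(0,1)$, and $\epsilon_0>0$ such that $v\in L^{q_0}\subset H^{-b+\epsilon_0}$, and such that $s:=b+d/2$ satisfies
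\[
s<2\ \text{ in case (A)},\qquad \max\{2,s_0\}<s<5/2\ \text{ in case (B)}.
\]
In both cases
\[
\theta:=\min\{1,2-s/2\}>3/4 .
\]
Let $\cV$ be the set of even Borel functions in $L^{q_0}$ that are bounded below. We write $\norm f_*^2=\sum_k\ang k^{-2b}|\wh f(k)|^2$, so that $\norm f_*\le C\norm f_{L^{q_0}}$.

The heat kernel $\psi^t$ on $\Lambda$ has $\wh\psi^t(k)=\ee^{-2\pi^2t|k|^2}$. For all $t>0$,
\begin{gather}
\psi^t(x)\asymp(1+t^{-d/2})\,\ee^{-|x|^2/2t},\qquad \psi^t(x)\le\psi^t(0),\label{heat}\\
\norm{\psi^t*f}_{L^2}^2\le C(1+t^{-b})\norm f_*^2,\qquad \norm{\psi^t*f}_{L^\infty}\le C(1+t^{-s/2})\norm f_* .\label{smooth}
\end{gather}
We have $G_\nu=\nu\sum_T\ee^{-\kappa T}\psi^T$ and $0\le\wh G-\wh G_\nu\le\nu\wedge\wh G$. Consequently
\begin{equation}\label{Gfacts}
\varrho\le C\nu^{-1/2},\qquad\norm{G-G_\nu}_{L^2}\le C\nu^{1/4},\qquad 0\le\wh{G_\nu^2}(k)\le\wh{G^2}(k)\le C\ang k^{-1},
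\end{equation}
and $\varrho\asymp\nu^{-1/2}$ if $d=3$. Since $\psi^{2T}\le C\psi^t$ for $t\in[2T,2T+\nu]$, we also have
\begin{equation}\label{Gdom}
G_\nu\le C\nu\sum_T\ee^{-\kappa T}\psi^{2T}\le C\int_0^\infty\ee^{-\kappa t/2}\psi^t\,\dd t\le CG .
\end{equation}

\subsection{Brownian paths}
Let $\bW^T_{x,y}$ be the measure of the Brownian bridge on $\Lambda$ from $x$ at time $0$ to $y$ at time $T$, with total mass $\psi^T(x-y)$. The measure $\Q^T_{x,y}=\bW^T_{x,y}/\psi^T(0)$ has mass at most one. Time reversal exchanges $x$ and $y$.

\begin{lemma}\label{lem:dom}
Let $I\subset[0,T]$ be an interval with $|I|<T$. Under $\Q^T_{x,y}$, the law of the increments on $I$ is bounded by $\psi^{T-|I|}(0)/\psi^T(0)$ times their law under Wiener measure. This ratio is bounded if $|I|\le3T/4$.
\end{lemma}
\begin{proof}
The density is $\psi^{T-|I|}(y-x-z)/\psi^T(0)$, where $z$ is the total increment over $I$.
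\end{proof}

\subsection{Poisson processes}
Let $\eta=\sum_i\delta_{x_i}$ be a Poisson process on a Polish space with finite intensity $\mu$. We write $\mu(g)=\int g\,\dd\mu$. In this context $\ang{\cdot,\cdot}$ and $\norm\cdot$ refer to $L^2(\mu)$, and kernels act by $(Ug)(x)=\int U(x,y)g(y)\mu(\dd y)$. For integrable $g$ and symmetric integrable $U$ put
\[
I_1(g)=\eta(g)-\mu(g),\qquad I_2(U)=\sum_{i\ne j}U(x_i,x_j)-2\eta(U1)+\ang{1,U1}.
\]
Both have mean zero. We use the standard identities \cite{LP}
\begin{equation}\label{poisson}
\E I_1(g)^2=\norm g^2,\qquad\E I_2(U)^2=2\norm U^2_{L^2(\mu\otimes\mu)},\qquad\E\,\ee^{-I_1(g)}=\ee^{\mu(\ee^{-g}-1+g)} .
\end{equation}
The last expression is at most $\ee^{\norm g^2/2}$ if $g\ge0$. The cumulant of $I_1(g)$ of order $j\ge2$ is $\mu(g^j)$. Hence, for even $q$,
\begin{equation}\label{cumulant}
\norm{I_1(g)}_{L^q(\P)}\le C\max_{2\le j\le q}\norm g_{L^j(\mu)} .
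\end{equation}

\section{Loop representation of the quantum many-body system}\label{sec:loops}

The results of this section are the representation in Proposition \ref{prop:ginibre} and the $L^2$ bound in Proposition \ref{prop:L2}.

\subsection{Partition function and reduced density matrices}
Let $\Omega$ be the space of continuous paths $\omega:[0,T]\to\Lambda$ with duration $T=T(\omega)\in\nu\mathbb N^*$. A path consists of $T/\nu$ \emph{strands} $\omega^{(j)}(t)=\omega(j\nu+t)$, where $0\le t\le\nu$. For $f\in\cV$ define, with values in $(-\infty,\infty]$,
\begin{gather*}
V_f(\omega,\tilde\omega)=\nu\sum_{j,l}\int_0^\nu f\big(\omega^{(j)}(t)-\tilde\omega^{(l)}(t)\big)\,\dd t,\\
A_f(\omega)=\nu\sum_{r<T}\int_0^{T-r}f\big(\omega(t+r)-\omega(t)\big)\,\dd t,\qquad S_f=A_f-m(f)T .
\end{gather*}
Thus $A_f$ is the interaction among distinct strands of one path. We extend $V_f$ bilinearly to signed measures on $\Omega$. The loop measure and the open path measures are
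\[
\mu=\nu\sum_T\frac{\ee^{-\kappa T}}T\int\dd x\,\bW^T_{x,x},\qquad\mu_{x,y}=\nu\sum_T\ee^{-\kappa T}\,\bW^T_{x,y}.
\]
They are finite, with $\mu(T)=\varrho$ and $\mu_{x,y}(1)=G_\nu(x-y)$. By \eqref{heat},
\begin{equation}\label{mumoments}
\mu\big(\bar T^\lambda(1+T)^j\big)\le C\qquad\text{for fixed }\lambda>3/2\text{ and }j\ge0 .
\end{equation}
We also have
\begin{equation}\label{means}
\mu\big(V_f(\omega,\cdot)\big)=\wh f(0)\,\varrho\,T(\omega),\qquad\mu(A_f)=\frac12\int fG_\nu^2 .
\end{equation}
The first identity is translation invariance. For the second, write $\mu(A_f)=\nu^2\sum_{r<T}\ee^{-\kappa T}\frac{T-r}T\int f\psi^r\psi^{T-r}$ and symmetrize in $r$ and $T-r$. If $f$ is continuous, then
\begin{equation}\label{diag}
\tfrac12V_f(\omega,\omega)=S_f(\omega)+\big(m(f)+\tfrac12\nu f(0)\big)T,\qquad\int V_f(\omega,\omega)\,\mu(\dd\omega)=\int fG_\nu^2+\nu\varrho f(0).
\end{equation}

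From now on $\eta$ is the Poisson process on $\Omega$ with intensity $\mu$, and $X_t$ is the collection of positions of its strands at time $t\in[0,\nu]$. A \emph{weighted family} $\xi$ is a finite list of paths $\omega_i$ with weights $t_i\in[0,1]$. We also write $\xi$ for the measure $\sum_it_i\delta_{\omega_i}$, and put $T_i=T(\omega_i)$. With the convention $0\cdot\infty=0$, define
\begin{align*}
\cE_f(\xi)&=\sum_{i<j}t_it_jV_f(\omega_i,\omega_j)+\sum_it_i^2S_f(\omega_i),\\
\cW_f(\xi)&=\tfrac12I_2(V_f)+I_1(S_f)+I_1\big(V_f(\xi,\cdot)\big)+\cE_f(\xi),\\
\cN(\xi)&=I_1(T)+\xi(T),\qquad\qquad \cW(\xi)=\cW_v(\xi)+\alpha_\nu\cN(\xi).
\end{align*}
We omit $\xi$ when it is empty. A list $\bo=(\omega_1,\dots,\omega_p)$ stands for the family with all weights equal to one. Set
\[
\Phi(\bo)=\E\,\ee^{-\cW(\bo)},\qquad\wh\Phi(\bo)=\sum_{I\subset\{1,\dots,p\}}(-1)^{p-|I|}\Phi(\bo_I).
\]

\begin{proposition}[Ginibre representation]\label{prop:ginibre}
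Let $F\ge0$ be a symmetric function of the particle positions, bounded for each particle number, and let $0\le t\le\nu$. Then
\begin{equation}\label{ginF}
\frac1{Z^0}\Tr\big(F\,\ee^{-tH/\nu}\,\ee^{-(1-t/\nu)H^0}\big)=\E\Big[F(X_0)\exp\Big(-\frac1\nu\int_0^t\cU(X_\sigma)\,\dd\sigma\Big)\Big].
\end{equation}
Moreover $\frac1\nu\int_0^\nu\cU(X_\sigma)\dd\sigma=\cW$, so that $\cZ=\E\,\ee^{-\cW}\ge1$. If $\cZ<\infty$, then
\begin{equation}\label{ginGamma}
\nu^p\Gamma_p(\bx,\by)=\frac1\cZ\sum_{\pi\in S_p}\int\prod_{i=1}^p\mu_{x_i,y_{\pi(i)}}(\dd\omega_i)\,\Phi(\bo),
\end{equation}
and the same formula holds with $\wh\Gamma_p$ and $\wh\Phi$ in place of $\Gamma_p$ and $\Phi$.
\end{proposition}
\begin{proof}
This is the representation of \cite{Gin}; we recall the bookkeeping. The Feynman--Kac formula holds for form sums with integrable potentials that are bounded below \cite{Sim}. It writes the trace in \eqref{ginF} as the integral of $F\exp(-\frac1\nu\int_0^t\cU)$ against
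\[
\sum_n\frac{\ee^{-\kappa\nu n}}{n!}\sum_{\pi\in S_n}\int\dd\bx\,\prod_{i=1}^n\bW^\nu_{x_i,x_{\pi(i)}} .
\]
Concatenate the strands along the cycles of $\pi$. There are $n!/\prod_ll^{n_l}n_l!$ permutations with $n_l$ cycles of length $l$. The measure therefore becomes $\sum_j\mu^{\otimes j}/j!$, whose mass is $Z^0$. This gives \eqref{ginF}. For $\Gamma_p$, with $n$ integrated variables, a permutation decomposes into cycles and $p$ open chains. There are $n!/(n-j)!$ ways to fill $j$ given places on the chains. This gives the measures in \eqref{ginGamma}.

For any collection of paths, the time average of the first term of \eqref{defU} is the sum of $V_v$ over unordered pairs of paths plus the sum of $A_v$ over paths. By \eqref{means}, the other terms of \eqref{defU} turn this into $\cW(\bo)$. Jensen's inequality gives $\cZ\ge1$. The last claim follows by inserting \eqref{ginGamma} and its free version into \eqref{defwick}.
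\end{proof}

\subsection{The interaction between paths}
For $\tau\in(0,\infty]$ define the nonnegative function of positive type
\[
\Pi_\tau=8\nu\sum_{T\le\tau}\ee^{-\kappa T}\psi^{T/4}(0)\int_0^T\psi^\sigma\,\dd\sigma .
\]

\begin{lemma}\label{lem:square}
Let $f\in\cV$ and $u=f*f*\Pi_\tau$.
\begin{enumerate}[label=(\roman*)]
\item The function $u$ is continuous and of positive type, and
\[
\nu^{1/2}u(0)+m(u)+\int V_u(\omega,\omega)\,\mu(\dd\omega)\le C\bar\tau^{(1-b)/2}\norm f_*^2 .
\]
\item For every signed measure $\chi$ on $\Omega$ with $|\chi|(T)<\infty$,
\[
\int_{T(\omega)\le\tau}V_f(\chi,\omega)^2\,\mu(\dd\omega)\le V_u(\chi,\chi).
\]
\item If $f$ is the sum of $v_1$ and a fixed positive constant, and $\tau\le1$, then $0\le u\le C\tau^cf$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) For $0\le\lambda\le1$ we have $\int_0^T\wh\psi^\sigma(k)\dd\sigma\le C(T^{1-\lambda}+T)\ang k^{-2\lambda}$. Moreover $\psi^{T/4}(0)\le C\bar T^{-3/2}$. We use this first with $\lambda=b/2$, and then with $\lambda=b$ and $\nu^{1/2}\le T^{1/2}$, to get
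\[
\wh\Pi_\tau(k)\le C\bar\tau^{(1-b)/2}\ang k^{-b},\qquad\nu^{1/2}\,\wh\Pi_\tau(k)\le C\bar\tau^{1-b}\ang k^{-2b}.
\]
The second bound controls $\nu^{1/2}u(0)=\nu^{1/2}\sum_k\wh u(k)$, and hence $\nu\varrho u(0)$. The first controls $\sum_k\wh u(k)\ang k^{-1}$, since $b<1$. By \eqref{Gfacts} it therefore controls $m(u)$ and $\int uG_\nu^2$. Now use \eqref{diag}.

(ii) We may assume that $f$ is a trigonometric polynomial. Indeed, the Fej\'er means $f_n$ satisfy $|\wh f_n|\le|\wh f|$, and $V_{f_n}(\chi,\cdot)\to V_f(\chi,\cdot)$ in $L^1(\mu)$, so Fatou's lemma applies. Put
\[
\ell_k(t,\omega)=\nu\sum_j\ee^{2\pi\ii k\cdot\omega^{(j)}(t)},
\]
and extend this linearly to measures. Then
\begin{equation}\label{Vfourier}
V_f(\chi,\tilde\chi)=\sum_k\wh f(k)\,\frac1\nu\int_0^\nu\ell_k(t,\chi)\overline{\ell_k(t,\tilde\chi)}\,\dd t .
\end{equation}
For $\tilde\chi=\delta_\omega$, different terms are orthogonal in $L^2(\mathbf 1_{T\le\tau}\mu)$, by translation invariance. It is therefore enough to show that the kernel
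\[
C_k(t,t')=\int_{T\le\tau}\ell_k(t,\omega)\overline{\ell_k(t',\omega)}\,\mu(\dd\omega)
\]
has operator norm at most $\wh\Pi_\tau(k)$ on $L^2([0,\nu],\dd t/\nu)$. Let $g_T$ be the $T$-periodic function equal to $\sum_l\wh\psi^\sigma(k-l)\wh\psi^{T-\sigma}(l)$ for $\sigma\in[0,T]$. It is even and nonnegative, and
\[
C_k(t,t')=\nu\sum_{T\le\tau}\frac{\ee^{-\kappa T}}T\,\nu^2\sum_{0\le j,j'<T/\nu}g_T(j\nu+t-j'\nu-t').
\]
By Schur's test the norm is at most $\nu\sum_{T\le\tau}\ee^{-\kappa T}\int_0^Tg_T$. For $\sigma\le T/2$ we have
\[
\sigma|k-l|^2+(T-\sigma)|l|^2\ge\tfrac14\sigma|k|^2+\tfrac14T|l|^2,
\]
so that $g_T(\sigma)\le\psi^{T/4}(0)\wh\psi^{\sigma/4}(k)$. This gives the required bound.

(iii) In case (A), \eqref{smooth} gives $u\le u(0)\le C\nu\sum_{T\le\tau}T^{1-s}\le C\tau^{2-s}$, and $f$ is bounded away from zero. In case (B) we have $c|x|^{-1}\le f\le C|x|^{-s}$ with $2<s<5/2$. Hence $f*f\le C|x|^{3-2s}$, and for $\sigma\le1$
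\[
\psi^\sigma*f*f\le C(|x|+\sqrt\sigma)^{3-2s}\le C\sigma^{2-s}|x|^{-1}\le C\sigma^{2-s}f .
\]
It follows that $u\le C\tau^{5/2-s}f$.
\end{proof}

\subsection{The self-interaction}

\begin{lemma}\label{lem:self}
Let $f\in\cV$. Uniformly in $T,x,y$,
\begin{equation}\label{selfL2}
\norm{S_f}_{L^2(\Q^T_{x,y})}\le C\norm f_*\,\bar T^\theta(1+T)^2 .
\end{equation}
If $f\ge0$ and $\norm f_*\le M$, then
\begin{equation}\label{selfexp}
\int\exp\big(-S_f/\bar T^\theta\big)\,\dd\Q^T_{x,y}\le C_M\,\ee^{C_MT}.
\end{equation}
\end{lemma}
\begin{proof}
By homogeneity we may assume $\norm f_*\le M$ throughout, and let constants depend on $M$. For a lag $r$ and an interval $J$ put
\[
L(r,J)=\int_Jf\big(\omega(t+r)-\omega(t)\big)\,\dd t .
\]
Under Wiener measure its mean is $|J|\,g(r)$, where $g(r)=(\psi^r*f)(0)$. Suppose that $|J|\le\min\{1,r/2\}$, and let $t,t'\in J$ be at distance $\sigma$. The two increments share a piece of duration $r-\sigma\ge r/2$, and each has an independent piece of duration $\sigma$. The expectation of the product of the two integrands is therefore $\int\psi^{r-\sigma}(\psi^\sigma*f)^2$. By \eqref{smooth},
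\begin{equation}\label{block}
\E L(r,J)^2\le C\psi^r(0)\,|J|^{2-b}.
\end{equation}

Let $r_0=\bar T/4$ and $J_r=[0,(T-r)/2]$. We write $S_f=S^{(1)}+S^{(2)}+S^{(3)}+S^{(4)}$, where
\begin{gather*}
S^{(1)}=\nu\sum_{r\le r_0}\big(L(r,J_r)-|J_r|g(r)\big),\qquad
S^{(3)}=\nu\sum_{r\le r_0}(T-r)g(r)-T\nu\sum_r\ee^{-\kappa r}g(r),\\
S^{(4)}=\nu\sum_{r_0<r<T}L(r,[0,T-r]),
\end{gather*}
and $S^{(2)}$ is $S^{(1)}$ evaluated on the reversed path.

We first study $S^{(1)}$ under Wiener measure. Say that a centred variable $R$ has \emph{size} $\sigma$ if $\E R^2\le\sigma^2$ and, in the case $f\ge0$, also $\E\,\ee^{-\lambda R}\le\ee^{\lambda^2\sigma^2/2}$ for all $\lambda\ge0$. Sizes add under arbitrary sums, by the inequalities of Minkowski and H\"older. Their squares add under independent sums. Since $\ee^{-x}\le1-x+x^2/2$ for $x\ge0$, the variable $L-\E L$ has size $(\E L^2)^{1/2}$.

Cut $J_r$ into at most $T/r$ consecutive blocks of length $r/2$, the last possibly shorter. Blocks whose indices agree modulo $3$ depend on disjoint increments, and so give independent variables. By \eqref{block}, $S^{(1)}$ has size
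\[
C\nu\sum_{r\le r_0}(T/r)^{1/2}\,r^{1-s/2}\le CT^{1/2}\bar T^{(3-s)/2}\le C\bar T^\theta(1+T)^{1/2}.
\]
It depends only on the increments in $[0,5T/8]$. By Lemma \ref{lem:dom}, both resulting bounds hold under $\Q^T_{x,y}$ up to a constant factor. The same is true of $S^{(2)}$.

The term $S^{(3)}$ is deterministic. By \eqref{smooth} and $s\neq2$,
\[
|S^{(3)}|\le C(1+T)\,\nu\sum_{r\le r_0}r^{1-s/2}+CT\nu\sum_{r>r_0}\ee^{-\kappa r}(1+r^{-s/2})\le C\bar T^\theta(1+T).
\]
If $f\ge0$ then $S^{(4)}\ge0$, and \eqref{selfexp} follows by Cauchy--Schwarz.

It remains to bound $S^{(4)}$ in $L^2$. For $r>r_0$, cut $[0,T-r]$ into $\lceil8\max\{T,1\}\rceil$ equal blocks $J$. Then $|J|\le\min\{1,r/2,(T-r)/2\}$ and $\psi^r(0)\le C\psi^T(0)$. Lemma \ref{lem:dom} and \eqref{block} give
\[
\int L(r,J)^2\,\dd\Q^T_{x,y}\le C\psi^{T-r}(0)\,|J|^{2-b}\le C\big((T-r)\wedge1\big)^{2-s}.
\]
Summing the square roots over $J$ and $r$ yields $\norm{S^{(4)}}_{L^2(\Q^T_{x,y})}\le C\bar T^\theta(1+T)^2$.
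\end{proof}

\begin{proposition}\label{prop:L2}
For $f\in\cV$ we have $\norm{S_f}_{L^2(\mu)}+\norm{\cW_f}_{L^2(\P)}\le C\norm f_*$.
\end{proposition}
\begin{proof}
The bound on $S_f$ follows from \eqref{selfL2}, \eqref{mumoments}, and $2\theta>3/2$. Lemma \ref{lem:square} with $\tau=\infty$ gives $\norm{V_f}_{L^2(\mu\otimes\mu)}\le C\norm f_*$. Now apply \eqref{poisson}.
\end{proof}

\section{Stability}\label{sec:stab}

Our aim in this section is the following bound. For the empty family it states that $\ee^{-\cW}$ is bounded in every $L^q(\P)$; in particular $Z<\infty$.

\begin{proposition}\label{prop:stab}
Let $1\le q<\infty$. There is a function $Y:\Omega\to[1,\infty)$ such that $\sup_{T,x,y}\norm Y_{L^j(\Q^T_{x,y})}\le C_j$ for every $j<\infty$, and such that for every weighted family $\xi$
\[
\norm{\ee^{-\cW(\xi)}}_{L^q(\P)}\le C\exp\Big(-\frac12\sum_{i<j}t_it_jV_{v_1}(\omega_i,\omega_j)\Big)\prod_iY(\omega_i).
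\]
The function $Y$ may depend on $\nu$, but the constants do not.
\end{proposition}

\subsection{An inequality for double Poisson integrals}

\begin{proposition}\label{prop:poisson}
Let $\eta$ be a Poisson process on a Polish space with any finite intensity $\mu$. Let $0\le U\le V$ be symmetric kernels with $\norm V_{L^2(\mu\otimes\mu)}\le1/8$. Put $J(x)=I_1(V(x,\cdot))$ and $B(x)=\norm{V(x,\cdot)}^2$. Then
\[
\E\exp\Big(-\tfrac12I_2(U)-4\norm J^2-7\eta(B)\Big)\le1 .
\]
\end{proposition}
\begin{proof}
Let $F=\frac12I_2(U)+4\norm J^2+7\eta(B)$, which is integrable. Let $g(\eta)$ be a probability density that is bounded and bounded away from zero. Write $\tilde\E=\E[g\,\cdot\,]$ and $\Ent=\tilde\E\log g$. We shall prove that
\begin{equation}\label{entropygoal}
\tilde\E F\ge-\Ent .
\end{equation}
This suffices. Indeed, let $F_n$ be the truncation of $F$ to $[-n,n]$, and take $g$ proportional to $\ee^{-F_n}$. Then \eqref{entropygoal} gives
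\[
\log\E\,\ee^{-F_n}\le\tilde\E(F-F_n)\le\ee^{-n}\,\E|F|\big/\E\,\ee^{-F_n}\longrightarrow0,
\]
and the claim follows by Fatou's lemma.

\emph{Step 1: change of intensity.} Realize $\eta$ as $\eta_1$, where $\eta_t$ consists of the points that have arrived by time $t$ in a Poisson process of intensity $\dd t\,\mu(\dd x)$. Put
\[
g_t(\chi)=\E\,g(\chi+\eta_{1-t}),\qquad\lambda_t(x)=\frac{g_t(\eta_{t-}+\delta_x)}{g_t(\eta_{t-})}.
\]
The process $\lambda$ is predictable, bounded, and bounded away from zero. We have $g_0(0)=1$, $g_1=g$, and $\partial_tg_t(\chi)=-\int(g_t(\chi+\delta_x)-g_t(\chi))\mu(\dd x)$. Hence
\[
\log g(\eta_1)=\int\log\lambda_t(x)\,\eta(\dd t,\dd x)-\int(\lambda_t(x)-1)\,\dd t\,\mu(\dd x).
\]
By Girsanov's theorem for marked point processes \cite[Chapter VIII]{Bre}, the process has compensator $\lambda_t(x)\dd t\,\mu(\dd x)$ under $\tilde\E$. Let $\varphi(z)=(1+z)\log(1+z)-z$ and $D=\int_0^1\lambda_t\dd t-1\ge-1$. By Jensen's inequality,
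\begin{equation}\label{ent}
\Ent=\tilde\E\int_0^1\mu\big(\varphi(\lambda_t-1)\big)\dd t\ge\tilde\E\,\mu(\varphi(D))\ge\tfrac12\tilde\E\norm{D_-}^2,
\end{equation}
where $D=D_+-D_-$ is the decomposition into positive and negative parts.

The measure $M=\eta-(1+D)\mu$ is the value at time $1$ of the compensated process $M_t$. For deterministic $f\in L^2(\mu)$ we therefore have
\begin{equation}\label{mart}
\tilde\E M(f)=0,\qquad\tilde\E M(f)^2=\tilde\E\ang{f^2,1+D}=\tilde\E\,\eta(f^2).
\end{equation}
For bounded $f\ge0$, the exponential martingale and the bound $\ee^{-f}-1+f\le f^2/2$ give
\begin{equation}\label{expmart}
\tilde\E\exp\big(-M(f)-\tfrac12\ang{f^2,1+D}\big)\le1 .
\end{equation}

\emph{Step 2: expansion of the double integral.} Let $K=U\wedge\frac12$. Since $0\le U-K\le V^2/2$,
\begin{equation}\label{trunc}
\tfrac12I_2(U)\ge\tfrac12I_2(K)-\eta\big((U-K)1\big)\ge\tfrac12I_2(K)-\tfrac12\eta(B).
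\end{equation}
Write $(KM)(x)=M(K(x,\cdot))$, and insert $\eta-\mu=M+D\mu$ into $I_2(K)$. The off-diagonal integral against $M\otimes M$ equals $2\int(KM_{t-})(x)\,M(\dd t,\dd x)$, which has mean zero. Thus
\begin{equation}\label{expand}
\tfrac12\tilde\E I_2(K)=\tilde\E\ang{D,KM}+\tfrac12\tilde\E\ang{D,KD}.
\end{equation}
Let $K_2(x,y)=K(x,y)^2$ and $R=-2KM-2K_2(1+D)$. By \eqref{expmart}, $\tilde\E\,\ee^{R(x)}\le1$ for every $x$. Young's inequality $(1+D)R\le\varphi(D)+\ee^R-1$ and \eqref{ent} now give $\tilde\E\ang{1+D,R}\le\Ent$. Using \eqref{mart}, we obtain
\begin{align*}
\tilde\E\ang{D,KM}&\ge-\tfrac12\Ent-\tilde\E\ang{1+D,K_2(1+D)}\\
&\ge-\tfrac12\Ent-\tilde\E\ang{D,K_2D}-2\tilde\E\,\eta(B).
\end{align*}
In the last step we used $\ang{1+D,K_2(1+D)}\le\ang{D,K_2D}+2\ang{1+D,K_21}$ and $K_21\le B$.

\emph{Step 3: the quadratic term.} Since $0\le K-2K_2\le V$, and $V$ has operator norm at most $1/8$,
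\begin{align*}
\tfrac12\ang{D,(K-2K_2)D}\ge-\ang{D_+,VD_-}&=-\ang{VD,D_-}-\ang{D_-,VD_-}\\
&\ge-2\norm{VD}^2-\tfrac14\norm{D_-}^2 .
\end{align*}
We have $VD=J-VM$, and $\tilde\E\norm{VM}^2=\tilde\E\,\eta(B)$ by \eqref{mart}. By \eqref{ent}, the expectation of the right-hand side is therefore at least
\[
-4\tilde\E\norm J^2-4\tilde\E\,\eta(B)-\tfrac12\Ent .
\]
Combining this with Step 2 gives $\frac12\tilde\E I_2(U)\ge-\Ent-4\tilde\E\norm J^2-\frac{13}2\tilde\E\,\eta(B)$, which proves \eqref{entropygoal}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:stab}}
Let $Q=4q$, $c_0=\wh v_2(0)/3$, $w=v_1+2c_0$, and $u=w*w*\Pi_\tau$. By Lemma \ref{lem:square} we can fix $\tau\in(0,1]$, independently of $\nu$, such that
\begin{equation}\label{tau}
33Qu\le w/2,\qquad Q^2\int V_u(\omega,\omega)\,\mu(\dd\omega)\le1/64 .
\end{equation}
Put $w_j=w-jQu$. For $0\le j\le33$ we have $c_0+v_1/2\le w_j\le w$, and hence $\norm{w_j}_*\le C$.

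\emph{Step 1: short loops.} In this step we restrict $\mu$ and $\eta$ to $\{T\le\tau\}$, keeping the same notation. We denote the corresponding versions of $\cW_f$ and $\cN$ by $\cW'_f$ and $\cN'$. We claim that, for $\alpha'$ in a fixed bounded set,
\begin{equation}\label{short}
\big\lVert\exp\big(-\cW'_v(\xi)-\alpha'\cN'(\xi)\big)\big\rVert_{L^q(\P)}\le C\exp\big(-\cE_{w_{33}}(\xi)\big).
\end{equation}
Here $C$ does not depend on $\xi$, and in particular not on the number of its paths.

Write $v=w_{16}+f$, where $f=v_2-2c_0+16Qu$. Both $u$ and $f$ are continuous and of positive type. For both, the coefficient of $T$ and the integral in \eqref{diag} are bounded, by Lemma \ref{lem:square}(i) and \eqref{Gfacts}. Let $R=1+|I_1(T)|+\xi(T)$. Then \eqref{diag} gives
\begin{equation}\label{tame}
\tfrac12\int V_f(\omega,\omega)\,\eta(\dd\omega)=I_1(S_f)+O(R),\qquad\tfrac12V_f(\xi,\xi)=\cE_f(\xi)+O(R),
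\end{equation}
and likewise for $u$. With $\chi=\eta-\mu+\xi$, it follows that $\cW'_f(\xi)=\frac12V_f(\chi,\chi)+O(R)$.

Define $J$ and $B$ as in Proposition \ref{prop:poisson} for the kernel $V_w$, and let $g=V_w(\xi,\cdot)$. Then $V_w(\chi,\cdot)=J+g$. The function $v_2-3c_0$ is of positive type, and the constant potential $c_0$ contributes $c_0\cN'(\xi)^2$ to $V_f(\chi,\chi)$. Hence Lemma \ref{lem:square}(ii) yields
\[
\tfrac12V_f(\chi,\chi)\ge\tfrac{c_0}2\cN'(\xi)^2+8Q\norm{J+g}^2\ge\tfrac{c_0}2\cN'(\xi)^2+4Q\norm J^2-8Q\norm g^2 .
\]
The same lemma and \eqref{tame} for $u$ give
\[
\eta(B)\le2I_1(S_u)+CR,\qquad\norm g^2\le2\cE_u(\xi)+CR .
\]
We add $\cW'_{w_{16}}(\xi)+\alpha'\cN'(\xi)$ to $\cW'_f(\xi)$, and add and subtract $7Q\eta(B)+\frac Q2\norm g^2$. This gives
\[
\cW'_v(\xi)+\alpha'\cN'(\xi)\ge F_1+F_2+F_3+F_4+\cE_{w_{33}}(\xi),
\]
where, for some constant $C_1$,
\begin{align*}
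F_1&=\tfrac12I_2(V_{w_{16}})+4Q\norm J^2+7Q\eta(B),&F_2&=I_1(S_{w_{30}}),\\
F_3&=I_1\big(V_{w_{16}}(\xi,\cdot)\big)+\tfrac Q2\norm g^2,&F_4&=\tfrac{c_0}2\cN'(\xi)^2-C_1R .
\end{align*}
By H\"older's inequality, \eqref{short} follows if $\E\,\ee^{-QF_i}\le C$ for each $i$.

For $F_1$, apply Proposition \ref{prop:poisson} to $QV_{w_{16}}\le QV_w$. Its hypothesis holds by \eqref{tau} and Lemma \ref{lem:square}(ii).

For $F_2$, note that $\ee^{-x}-1+x\le x^2/2+\epsilon^2\ee^{-x/\epsilon}$ for $x\in\mathbb R$ and $0<\epsilon\le1$. Take $x=QS_{w_{30}}$ and $\epsilon=T^\theta$. Then \eqref{poisson}, Lemma \ref{lem:self}, and \eqref{mumoments} give $\log\E\,\ee^{-QF_2}\le C\mu(T^{2\theta})\le C$.

For $F_3$, use \eqref{poisson} and $0\le V_{w_{16}}(\xi,\cdot)\le g$.

For $F_4$, we have $R\le1+|\cN'(\xi)|+2\xi(T)\le1+3|\cN'(\xi)|-2I_1(T)$. Hence $F_4\ge2C_1I_1(T)-C$, and we conclude using \eqref{poisson} and $\mu(T^2)\le C$.

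\emph{Step 2: long loops.} Define $Y=1+\exp(-S_{w_{33}})$. We have $S_{w_{33}}=S_{w_{33}-c_0}+S_{c_0}$, where $w_{33}-c_0\ge0$ and $S_{c_0}\ge c_0T^2/2-CT$. By \eqref{selfexp},
\[
\int Y^j\,\dd\Q^T_{x,y}\le C+C\ee^{CT-jc_0T^2/2}\le C .
\]

Let $\mu''$ and $\eta''$ be the restrictions of the full intensity and process to $\{T>\tau\}$. The quantities $\mu''(1)$ and $\varrho''=\mu''(T)$ are bounded. So is $\mu''(|S_v|)$, by Proposition \ref{prop:L2}. Append the loops of $\eta''$ to $\xi$ with weight one. Since $\mu''(V_v(\omega,\cdot))=\wh v(0)\varrho''T(\omega)$, the definitions give
\[
\cW(\xi)=\cW'_v(\xi+\eta'')+\big(\alpha_\nu-\wh v(0)\varrho''\big)\cN'(\xi+\eta'')+O(1).
\]
We condition on $\eta''$, which is independent of the short loops, and apply \eqref{short}. Since $w_{33}\ge0$, we have $\cE_{w_{33}}(\xi+\eta'')\ge\cE_{w_{33}}(\xi)+\eta''(S_{w_{33}})$. Moreover
\[
\E\exp\big(-q\eta''(S_{w_{33}})\big)\le\exp\big(\mu''(Y^q)\big)\le C .
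\]
Thus $\norm{\ee^{-\cW(\xi)}}_{L^q(\P)}\le C\exp(-\cE_{w_{33}}(\xi))$. The proposition follows from $w_{33}\ge v_1/2$ and $\exp(-t_i^2S_{w_{33}})\le Y$. \qed

\begin{remark}\label{rem:degenerate}
The condition $\wh v_2(0)>0$ is used only in this proof. Suppose instead that $v=v_2$ is any continuous function of positive type and that $\alpha_\nu=m(v)+\nu v(0)/2$. Then \eqref{diag} gives $\cW(\xi)\ge\frac12V_v(\chi,\chi)-C\ge-C$, with $\chi=\eta-\mu+\xi$. So Proposition \ref{prop:stab} holds with $Y=1$.
\end{remark}

\section{Mean-field limit}\label{sec:mf}

\subsection{Partition function and Gibbs state}
A Gaussian integration in each Fourier mode gives Glauber's formula
\begin{equation}\label{glauber}
\ee^{-H^0}/Z^0=\E\,|\Psi\rangle\langle\Psi| .
\end{equation}
In the state $\Psi$, the particle positions form a Poisson process of intensity $|\phi_\nu|^2/\nu$. By \eqref{ginF} with $t=0$, the law of $X_0$ is the corresponding mixture. We can therefore realize $\eta$ and $\phi$ on one probability space so that:
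\begin{itemize}
\item given $\phi$, the configuration $X_0$ is Poisson with intensity $|\phi_\nu|^2/\nu$;
\item given $X_0$, the variables $\eta$ and $\phi$ are independent.
\end{itemize}

\begin{proposition}\label{prop:coupling}
The limit \eqref{defW} exists in $L^2(\P)$, and $\ee^{-W}\in L^q(\P)$ for all $q<\infty$. Under the above coupling, $\norm{\cW-W}_{L^2(\P)}\le C\nu^c$.
\end{proposition}
\begin{proof}
Let $N_k(t)=I_1(\ell_k(t,\cdot))$ and $\fn^\nu_k=\int\ee^{2\pi\ii k\cdot x}(|\phi_\nu|^2-\varrho)\dd x$. Note that $N_0=I_1(T)$ does not depend on $t$. We compare $N_k(t)$ with $\fn_k$ in three steps.

Apply Lemma \ref{lem:dom} to each half of the interval $[j\nu,j\nu+t]$, and sum over the strands. This gives $\norm{\ell_k(t,\cdot)-\ell_k(0,\cdot)}_{L^2(\Q^T_{x,x})}\le CT|k|\nu^{1/2}$. Hence
\[
\E|N_k(t)-N_k(0)|^2\le C\nu|k|^2\mu(T^2)\le C\nu|k|^2 .
\]
Conditioning on $\phi$ gives $\E|N_k(0)-\fn^\nu_k|^2=\nu\varrho\le C\nu^{1/2}$. Finally, by Wick's rule and \eqref{Gfacts},
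\begin{align*}
\E|\fn^\nu_k-\fn_k|^2&=\sum_l\Big(\big(\wh G(l)\wh G(l+k)\big)^{1/2}-\big(\wh G_\nu(l)\wh G_\nu(l+k)\big)^{1/2}\Big)^2\\
&\le2\norm G_{L^2}\norm{G-G_\nu}_{L^2}\le C\nu^{1/4}.
\end{align*}

Since $|\ell_k|\le T$, the variables $N_k(t)$ are bounded in $L^6(\P)$ by \eqref{cumulant}. So are the $\fn_k$. Interpolation gives $\norm{N_k(t)-\fn_k}_{L^4(\P)}\le C\ang k\nu^{1/32}$.

For a real even trigonometric polynomial $f$, \eqref{diag} and \eqref{Vfourier} give
\[
\cW_f=\frac12\sum_k\wh f(k)\frac1\nu\int_0^\nu|N_k(t)|^2\dd t-m(f)N_0-\frac12\int fG_\nu^2-\frac{\nu f(0)}2(N_0+\varrho).
\]
Comparing with \eqref{defWf} and using \eqref{Gfacts}, we find
\[
\norm{\cW_f-W_f}_{L^2(\P)}\le C\nu^{1/32}\sum_k\ang k|\wh f(k)| .
\]
Letting $\nu\to0$ in Proposition \ref{prop:L2} gives $\norm{W_f}_{L^2(\P)}\le C\norm f_*$. Since $\norm{v-v^K}_*\le CK^{-\epsilon_0}$, the limit \eqref{defW} exists. As $\wh v$ is bounded,
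\[
\norm{\cW-W}_{L^2(\P)}\le C\big(K^{-\epsilon_0}+K^4\nu^{1/32}+|\alpha_\nu-\alpha|\big).
\]
Choose $K=\nu^{-1/256}$. In particular $\cW\to W$ in law, so $\E\,\ee^{-qW}\le\liminf_{\nu\to0}\E\,\ee^{-q\cW}<\infty$ by Proposition \ref{prop:stab}.
\end{proof}

\begin{proposition}\label{prop:state}
The estimate \eqref{mainstate} holds.
\end{proposition}
\begin{proof}
Let $\Delta_\nu=\norm{\ee^{-\cW/2}-\ee^{-W/2}}_{L^2(\P)}$. We have
\[
|\ee^{-x/2}-\ee^{-y/2}|^2\le|\ee^{-x}-\ee^{-y}|\le|x-y|(\ee^{-x}+\ee^{-y}).
\]
Propositions \ref{prop:stab} and \ref{prop:coupling} therefore give $\Delta_\nu^2+|\cZ-\zeta|\le C\nu^c$.

Put $F(X_0)=\E[\ee^{-\cW/2}\mid X_0]$, which is bounded for each particle number. By conditional independence,
\begin{equation}\label{pythagoras}
\Delta_\nu^2=\E\big(\ee^{-\cW/2}-F(X_0)\big)^2+\E\big(F(X_0)-\ee^{-W/2}\big)^2 .
\end{equation}
Consider the operators $O_1=\ee^{-H/2}/\sqrt{Z^0}$ and $O_2=F\ee^{-H^0/2}/\sqrt{Z^0}$. Their squared Hilbert--Schmidt norms are $\E\,\ee^{-\cW}$ and $\E F(X_0)^2$. Their inner product is \eqref{ginF} with $t=\nu/2$. By time reversal and $X_\nu=X_0$, we may replace the interval $[0,\nu/2]$ there by $[\nu/2,\nu]$. Averaging the two expressions and using convexity of the exponential, we get
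\[
\Tr O_1^*O_2\ge\E\big[F(X_0)\,\ee^{-\cW/2}\big].
\]
By \eqref{pythagoras}, the Hilbert--Schmidt norm of $O_1-O_2$ is at most $\Delta_\nu$. Hence $\Tr|\ee^{-H}/Z^0-O_2O_2^*|\le C\Delta_\nu$.

By \eqref{glauber}, $O_2O_2^*=\E\,|F\Psi\rangle\langle F\Psi|$. Moreover $\E\norm{F\Psi-\ee^{-W/2}\Psi}^2$ is the last term of \eqref{pythagoras}. Thus $O_2O_2^*$ is within $C\Delta_\nu$ of $\E[\ee^{-W}|\Psi\rangle\langle\Psi|]$ in trace norm. It remains to normalize, using $\cZ,\zeta\ge1$.
\end{proof}

\subsection{Correlation functions}
From now on, $Y$ is the function from Proposition \ref{prop:stab} with $q=2$. By Cauchy--Schwarz and \eqref{heat},
\begin{equation}\label{WY}
\int Y\,\dd\bW^T_{x,y}\le C\big(\psi^T(x-y)\psi^T(0)\big)^{1/2}\le C\psi^{2T}(x-y).
\end{equation}
Together with \eqref{ginGamma} and \eqref{Gdom}, this gives
\begin{equation}\label{pointwise}
0\le\nu^p\Gamma_p\le C\gamma^0_p .
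\end{equation}

\begin{lemma}\label{lem:weak}
For unit vectors $f_i,g_i\in L^2(\Lambda)$,
\[
\big|\ang{f_1\otimes\dots\otimes f_p,(\nu^p\Gamma_p-\gamma_p)\,g_1\otimes\dots\otimes g_p}\big|\le C\nu^c .
\]
The same holds for $\nu^p\wh\Gamma_p-\wh\gamma_p$. In particular $0\le\gamma_p\le C\gamma_p^0$, and both differences tend to zero weakly in $L^2$.
\end{lemma}
\begin{proof}
By polarization we may take all vectors equal to one unit vector $f$. Let $N_f$ be the number of particles in the mode $f$, and let $O_j=\nu^jN_f(N_f-1)\cdots(N_f-j+1)$. The expectations of $O_j$ in the two states of \eqref{mainstate} are
\[
\ang{f^{\otimes j},\nu^j\Gamma_jf^{\otimes j}}\qquad\text{and}\qquad\zeta^{-1}\E\big[\ee^{-W}|\ang{f,\phi_\nu}|^{2j}\big].
\]
They are bounded, by \eqref{pointwise} and Proposition \ref{prop:coupling}. Since $O_p^2\le C\sum_{j=p}^{2p}O_j$, the expectations of $O_p^2$ are bounded too. The two laws of $N_f$ are within $C\nu^c$ in total variation. By Cauchy--Schwarz, the two expectations of $O_p$ differ by at most $C\nu^{c/2}$. Replacing $\phi_\nu$ by $\phi$ costs $C\nu^{1/2}$, because $\ang{f,\phi-\phi_\nu}$ is Gaussian with variance at most $\nu$.

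The analogous estimate for $\nu^p\Gamma^0_p-\gamma^0_p$ follows from $|\wh G-\wh G_\nu|\le\nu$. The claim for the Wick-ordered kernels then follows from \eqref{defwick}. The last statement follows from \eqref{pointwise} and $\gamma_p^0\in L^2$.
\end{proof}

To upgrade this to strong convergence we need a modulus of continuity that is uniform in $\nu$. For a $p$-particle kernel $K$ write $K^\delta=(\ee^{-\delta h})^{\otimes p}K(\ee^{-\delta h})^{\otimes p}$.

\begin{proposition}\label{prop:smoothing}
There is $\delta_0>0$ such that for all $\nu$ and all $\delta\in\nu\mathbb N^*$ with $\delta\le\delta_0$,
\begin{equation}\label{smoothL1}
\nu^p\norm{\Gamma_p-\Gamma_p^\delta}_{L^1}\le C\delta^c .
\end{equation}
In case (A) we also have
\begin{equation}\label{smoothsup}
\nu^p\sup_{\bx,\by}\big|\wh\Gamma_p-\wh\Gamma_p^\delta\big|\le C\delta^c .
\end{equation}
\end{proposition}

We prepare the proof with two lemmas for case (A).

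\begin{lemma}\label{lem:kac}
In case (A), for every integer $j\ge2$ and every path $\tilde\omega$ of duration $\tilde T$,
\[
\norm{V_{|v|}(\tilde\omega,\cdot)}_{L^j(\Q^T_{x,y})}\le C\tilde T\,(T^{1-s/2}+T),\qquad\norm{V_{|v|}(\tilde\omega,\cdot)}_{L^j(\mu)}\le C\tilde T .
\]
\end{lemma}
\begin{proof}
The function $V_{|v|}(\tilde\omega,\cdot)$ is $\nu$ times a sum of $\tilde T/\nu$ terms of the form $L=\int_0^T|v|(\omega(t)-z(t))\dd t$, with deterministic $z$. It suffices to bound one such term. Split $[0,T]$ into halves. By Lemma \ref{lem:dom} and time reversal, we may work under Wiener measure.

Expand $L^j$ as a time-ordered integral, and integrate out the positions starting from the last one. By \eqref{smooth}, each step gives a factor
\[
C\int_0^T(1+t^{-s/2})\,\dd t\le C(T^{1-s/2}+T).
\]
This proves the first bound.

Under $\int\dd x\,\Q^T_{x,x}$ the starting point is uniform. In this case we stop when two factors remain, at times $t_1<t_2$. Their expectation is at most $\norm{\psi^{(t_2-t_1)/2}*|v|}_{L^2}^2\le C(1+(t_2-t_1)^{-b})$. Hence
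\[
\int\dd x\int L^j\,\dd\Q^T_{x,x}\le CT^{2-b}(1+T)^j .
\]
Multiply by $\nu\ee^{-\kappa T}\psi^T(0)/T$ and sum over $T$. The sum is bounded because $s<2$.
\end{proof}

\begin{lemma}\label{lem:gain}
In case (A), uniformly in the endpoints,
\[
\int\prod_{i=1}^p\Q^{T_i}_{x_i,y_i}(\dd\omega_i)\,|\wh\Phi(\bo)|\le C\prod_{i=1}^pT_i^{1-s/4}(1+T_i)^C .
\]
\end{lemma}
\begin{proof}
All interactions are finite almost everywhere, by Lemmas \ref{lem:self} and \ref{lem:kac}. Thus, with $\xi=\sum_it_i\delta_{\omega_i}$,
\[
\wh\Phi(\bo)=\E\int_{[0,1]^p}\partial_{t_1}\cdots\partial_{t_p}\ee^{-\cW(\xi)}\,\dd t_1\cdots\dd t_p .
\]
The exponent is a quadratic polynomial in the weights. The derivative is therefore $\ee^{-\cW(\xi)}$ times a finite linear combination, with bounded coefficients, of products of at most $p$ factors of the form
\[
T_i,\qquad I_1\big(V_v(\omega_i,\cdot)\big),\qquad S_v(\omega_i),\qquad V_v(\omega_i,\omega_j)\quad(i\ne j).
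\]
In each product every index occurs at least once, and each $S_v(\omega_i)$ occurs at most once.

Integrate first over $\eta$, using Cauchy--Schwarz and Proposition \ref{prop:stab}. The exponential contributes $C\prod_iY(\omega_i)$. By \eqref{cumulant} and Lemma \ref{lem:kac}, each factor of the second kind contributes $CT_i$.

Now apply H\"older's inequality in the paths. We put the product of the factors $S_v(\omega_i)$ in $L^2$, where its norm factorizes, and use \eqref{selfL2} with $\theta=1$. The factors $Y(\omega_i)$ have bounded moments. For $V_v(\omega_i,\omega_j)$ we apply Lemma \ref{lem:kac} in either variable and take the geometric mean. This bounds each of its $L^q$ norms by $C(T_iT_j)^{1-s/4}(1+T_i)(1+T_j)$. Thus every occurrence of the index $i$ contributes at most $CT_i^{1-s/4}(1+T_i)^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:smoothing}]
Cut a path $\omega$ of duration $T>2\delta$ into end pieces $\omega^-$, $\omega^+$ of duration $\delta$ and a middle piece $\omega^\circ$. Since $\delta\in\nu\mathbb N^*$, this partitions its strands. By the Markov property, $\nu^p\Gamma_p^\delta$ is given by \eqref{ginGamma} with $\Phi(\bo)$ replaced by $\Phi(\bo^\circ)\prod_i\mathbf 1_{T_i>2\delta}$. The same holds with hats. Let $4\delta\le\epsilon\le1$.

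\emph{Step 1: short paths.} Consider the part of \eqref{ginGamma} where some $T_i\le\epsilon$. By \eqref{WY}, its $L^1$ norm is at most $C\epsilon$. In case (A), Lemma \ref{lem:gain} bounds the corresponding part of $\nu^p\wh\Gamma_p$ uniformly by $C\epsilon^{2-d/2-s/4}$; the exponent is positive since $s<2$. The map $K\mapsto K^\delta$ contracts both norms. The same bounds therefore hold for the parts of $\nu^p\Gamma_p^\delta$ and $\nu^p\wh\Gamma^\delta_p$ where some $T_i\le\epsilon$.

\emph{Step 2: long paths.} Suppose that all $T_i>\epsilon$. Let $\Q=\prod_i\Q^{T_i}_{x_i,y_{\pi(i)}}$, and fix $I\subset\{1,\dots,p\}$. Since $T_i\ge4\delta$, we have $\psi^{T_i-2\delta}(0)\le C\psi^{T_i}(0)$. By the Markov property, $Y(\omega_i^\circ)$ then has bounded moments under $\Q$, as does $Y(\omega_i)$. We use $|\ee^{-x}-\ee^{-y}|\le(\ee^{-x}+\ee^{-y})(1\wedge|x-y|)$, Proposition \ref{prop:stab}, and Cauchy--Schwarz, first in $\eta$ and then in $\bo$. This gives
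\begin{equation}\label{trim}
\int|\Phi(\bo_I)-\Phi(\bo_I^\circ)|\,\dd\Q\le C\Big(\int\norm{\cW(\bo_I)-\cW(\bo_I^\circ)}_{L^2(\P)}\,\dd\Q\Big)^{1/2}.
\end{equation}
The norm on the right is at most
\begin{equation}\label{pieces}
C\delta+\sum_{i,\pm}\Big(\norm{V_v(\omega_i^\pm,\cdot)}_{L^2(\mu)}+|S_v(\omega_i^\pm)|\Big)+\sum_iA^\times(\omega_i)+\sum_{i\ne j,\pm}V_{|v|}(\omega_i^\pm,\omega_j),
\end{equation}
where $A^\times$ is the part of $A_{|v|}$ in which $t$ and $t+r$ lie in different pieces. We bound these terms in turn.

By Lemma \ref{lem:dom}, the law of an end piece (reversed, for $\omega^+$) is bounded by $C$ times Wiener measure. Lemma \ref{lem:square} with $u=v*v*\Pi_\infty$ gives
\[
\int\norm{V_v(\omega_i^\pm,\cdot)}_{L^2(\mu)}^2\dd\Q\le C\delta\Big(\nu u(0)+\nu\sum_{r<\delta}(\psi^r*u)(0)\Big)\le C\delta\big(\nu u(0)+m(u)\big)\le C\delta .
\]
Wiener measure on $[0,\delta]$ equals $\psi^\delta(0)\int\dd y\,\Q^\delta_{x,y}$. Hence \eqref{selfL2} gives $\int S_v(\omega_i^\pm)^2\dd\Q\le C\delta^{2\theta-3/2}$.

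For $A^\times$, let $r'=r\wedge(T-r)$. By \eqref{heat} and \eqref{smooth},
\[
\int|v|\big(\omega(t+r)-\omega(t)\big)\dd\Q^T_{x,y}=\frac1{\psi^T(0)}\int|v|(z)\psi^r(z)\psi^{T-r}(y-x-z)\,\dd z\le C(1+r'^{\,-s/2}).
\]
The relevant times $t$ form a set of measure at most $2(\delta\wedge r')\le2(\delta r')^{1/2}$. Since $s<3$, summing over $r$ gives $\int A^\times(\omega_i)\dd\Q\le C\delta^{1/2}(1+T_i)^2$.

Finally, $\int V_{|v|}(\omega_i^\pm,\omega_j)\dd\Q\le C\delta(1+T_j)$. In case (A) this holds for all endpoints, by Lemma \ref{lem:kac}. In either case it holds after integration over the endpoints, because $\omega_j(t)$ is then uniform and $v\in L^1$.

We conclude that \eqref{trim} is at most $C\delta^c\prod_i(1+T_i)$. This holds uniformly in the endpoints in case (A), and after integration over the endpoints in general.

\emph{Step 3: conclusion.} We have $\nu\sum_{T>\epsilon}\ee^{-\kappa T}\psi^T(0)(1+T)\le C\epsilon^{-1/2}$. By Steps 1 and 2, the left-hand sides of \eqref{smoothL1} and \eqref{smoothsup} are at most $C\epsilon^c+C\epsilon^{-p/2}\delta^c$. Take for $\epsilon$ a sufficiently small positive power of $\delta$.
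\end{proof}

\section{Proofs of Theorems \ref{thm:Lr}, \ref{thm:wick}, and \ref{thm:sharp}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:Lr}]
The estimate \eqref{mainstate} is Proposition \ref{prop:state}, and the pointwise bound is \eqref{pointwise}.

Fix $\delta\le\delta_0$, and let $\nu=\delta/n\to0$ in \eqref{smoothL1}. The weak convergence in Lemma \ref{lem:weak} gives $\norm{\gamma_p-\gamma_p^\delta}_{L^1}\le C\delta^c$. Applying the same lemma to translates of $\psi^\delta$ gives
\[
\sup_{\bx,\by}|\nu^p\Gamma_p^\delta-\gamma_p^\delta|\le C\nu^c\delta^{-pd/2}.
\]
Hence, for all $\delta\in\nu\mathbb N^*$ with $\delta\le\delta_0$,
\[
\norm{\nu^p\Gamma_p-\gamma_p}_{L^1}\le C\delta^c+C\nu^c\delta^{-pd/2}.
\]
Choosing $\delta$ comparable to a small power of $\nu$ proves the claim for $r=1$. For any admissible $r$ there is $\tilde r>r$ with $\gamma^0_p\in L^{\tilde r}$. Since $|\nu^p\Gamma_p-\gamma_p|\le C\gamma^0_p$, the claim follows by interpolation between $L^1$ and $L^{\tilde r}$.
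\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wick}]
As above, \eqref{smoothsup} and weak convergence give $\norm{\wh\gamma_p-\wh\gamma_p^\delta}_{L^\infty}\le C\delta^c$. The kernels $\wh\gamma_p^\delta$ are continuous, so $\wh\gamma_p$ has a continuous version. For this version, \eqref{smoothsup} and Lemma \ref{lem:weak} give
\[
\sup_{\bx,\by}|\nu^p\wh\Gamma_p-\wh\gamma_p|\le C\delta^c+C\nu^c\delta^{-pd/2}.
\]
Choose $\delta$ as before.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Fix $\nu$. We insert Proposition \ref{prop:stab} into \eqref{ginGamma}, and retain from $V_{v_1}(\omega_1,\omega_2)$ only the first strands during the time interval $[0,\nu/2]$. Cauchy--Schwarz and Lemma \ref{lem:dom} give
\[
\nu^2\Gamma_2(\bx,\by)\le C\varrho^2\Big(\E\exp\Big(-\nu\int_0^{\nu/2}v_1\big(x_1-x_2+\sqrt2B_t\big)\dd t\Big)\Big)^{1/2},
\]
where $B$ is a standard Brownian motion started at $0$. By the law of the iterated logarithm, almost surely $\int_0^\epsilon|B_t|^{-2}\dd t=\infty$ for every $\epsilon>0$. By Fatou's lemma, the integral in the exponent therefore tends to infinity almost surely as $x_1-x_2\to0$. Hence $\Gamma_2(\bx,\by)\to0$ in this limit, uniformly in $\by$.

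The operator $\nu\Gamma_1$ is positive, trace class, and translation invariant. Its kernel thus agrees almost everywhere with a continuous function of $x-y$, whose value at $0$ is
\[
\nu\Tr\Gamma_1=\varrho+\cZ^{-1}\E\big[I_1(T)\ee^{-\cW}\big]=\varrho+O(1).
\]
Now let all four arguments in \eqref{defwick} approach one point, outside a null set. Then $\nu^2\wh\Gamma_2$ tends to
\[
0-4\varrho\big(\varrho+O(1)\big)+2\varrho^2=-2\varrho^2+O(\varrho).
\]
Since $\varrho\asymp\nu^{-1/2}$, the claim follows.
\end{proof}

\end{document}
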